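\documentclass[10pt]{article}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\Spin}{\mathrm{Spin}(7)}
\newcommand{\hk}{\mathbin{\lrcorner}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}

\begin{document}

\title{Every compact manifold with holonomy $\Spin$ \\ is swept out by Cayley submanifolds}
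\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every compact $8$-manifold $M$ with holonomy $\Spin$ contains infinitely many closed immersed Cayley submanifolds. Their homology classes span $H_4(M;\Q)$, their tangent planes are dense among all Cayley planes, and there is a single continuous family of them which covers $M$. More precisely, every smooth positive density on the bundle of Cayley planes which defines a closed current is a limit of normalized Cayley submanifolds. In particular, every such $M$ is the target of nonconstant Smith immersions with compact domain.

The proof has two parts. We first build closed immersions which are almost Cayley. We then join many copies of them by Lawlor necks, in the pattern of an expander graph, and use the sizes of the necks to cancel the obstructions to solving the Cayley equation.
\end{abstract}

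\tableofcontents

\section{Introduction} \label{sec:intro}

Once the local theory of a geometric equation is understood, one wants to know whether it has any solutions on a given compact manifold. In several important cases the answer is that solutions always exist \emph{when the topological charge is large enough}:
\begin{enumerate}[(i)] \setlength\itemsep{-1mm}
\item a large multiple of an integral K\"ahler class is dual to a complex hypersurface, and there is an approximate version for symplectic manifolds~\cite{Don};
\item every compact oriented Riemannian $4$-manifold carries instantons of large charge~\cite{Taubes1};
\item every compact oriented $4$-manifold carries an anti-self-dual metric after connected sum with enough copies of $\overline{\C\mathbb P}{}^2$~\cite{Taubes2}.
\end{enumerate}
To our knowledge there has been no such theorem for the calibrated submanifolds of Harvey--Lawson~\cite{HL} in exceptional holonomy. The known compact Cayley submanifolds of compact manifolds with holonomy $\Spin$ come from special features of the ambient space, such as an involution or a nearby orbifold limit (see Joyce~\cite{Joyce-book}). By McLean~\cite{McLean} their deformations can be obstructed, so it is not even clear that they survive a change of metric.

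This existence question underlies several programmes. Cayley submanifolds are the expected bubbling loci of $\Spin$-instantons~\cite{Tian}, and they are the fibres of Cayley fibrations~\cite{Eng3}. Their conformal parametrizations are the Cayley \emph{Smith immersions} of Cheng--Karigiannis--Madnick~\cite{CKM} and Iliashenko--Karigiannis~\cite{IK}. These maps have a compactness theory~\cite{CKM}, and their critical sets were recently shown to be discrete~\cite{Ikonen, Iliashenko}. In~\cite[Section 5.4]{IK} it is asked how Smith maps might be constructed, and how families of Cayley submanifolds filling out a manifold can be reconciled with McLean's obstructions.

In this paper we solve the existence problem for the Cayley calibration. Let $(M^8, \Phi)$ be a compact connected manifold with a torsion-free $\Spin$-structure. We assume throughout that
\begin{equation} \label{eq:hyp}
\text{the bundle $\Lambda^2_7$ has no nonzero parallel section.}
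\end{equation}
This holds when the holonomy is $\Spin$. [Some hypothesis is needed, as generic flat tori show. See Section~\ref{sec:discussion}.] Let $\pi \colon G \to M$ be the bundle of Cayley planes. A smooth positive density $\mu$ on $G$ determines a $4$-form $T_\mu$ on $M$ by
$$ \int_G \alpha(P) \, d\mu(x,P) = \int_M \alpha \wedge T_\mu \quad \text{for all $\alpha \in \Omega^4(M)$}. $$
We call $\mu$ \emph{closed} if $dT_\mu = 0$. The $\Spin$-invariant density $\mu_0$, suitably normalized, has $T_{\mu_0} = \Phi$, so it is closed.

\begin{thm} \label{thm:main}
Let $\mu$ be a closed smooth positive density on $G$.
\begin{enumerate}[(a)] \setlength\itemsep{-1mm}
\item There are Cayley immersions $f_j \colon \Sigma_j \to M$ of closed $4$-manifolds, and constants $c_j > 0$, such that the varifolds $c_j^{-1} |f_j|$ converge to $\mu$.
\item If $\mu = \mu_0$, then each $f_j$ can be chosen in a continuous family of Cayley immersions of $\Sigma_j$, parametrized by a finite-dimensional ball, whose images cover $M$.
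\end{enumerate}
\end{thm}

Let $\cK \subset H_4(M;\R)$ be the set of Poincar\'e duals of the classes $[T_\mu]$.

\begin{cor} \label{cor:main}
The set $\cK$ is a nonempty open cone, and every rational class in $\cK$ has a positive multiple represented by a Cayley immersion. In particular, closed immersed Cayley submanifolds span $H_4(M;\Q)$.
\end{cor}

The last statement is the Cayley analogue of the Hodge conjecture. The proof of Theorem~\ref{thm:main} goes as follows.
\begin{itemize}
\item We construct closed immersions whose tangent planes are \emph{everywhere} close to Cayley planes (Theorem~\ref{thm:almost}). This is in the spirit of Sullivan's structure cycles~\cite{Sullivan}, and of the polyhedral chains with prescribed Gauss image of Burago--Ivanov~\cite{BI} and De Rosa--Lei--Young~\cite{DLY}. We remove the singularities using Brand's classifying spaces for branched coverings~\cite{Brand}.
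\item Two Cayley planes which meet negatively can be joined by a Lawlor neck~\cite{Lawlor}. Changing the size of the neck transfers a ``charge'' in $\Lambda^2_7$ from one plane to the other. We show that a suitable finite network of planes can redistribute charge arbitrarily, provided the total is conserved (Proposition~\ref{prop:network}). We install such networks along the edges of an expander graph, so that our estimates do not depend on the number of sheets.
\item We solve the Cayley equation by iteration, in a norm which keeps track of the conservation law (Section~\ref{sec:gluing}).
\end{itemize}
Gluing with a fixed number of Lawlor necks is due, among others, to Joyce~\cite{Joyce-V} for special Lagrangians and to Englebert~\cite{Eng2} for Cayley submanifolds. The idea of cancelling a cokernel with the parameters of many glued pieces goes back to Taubes~\cite{Taubes1, Taubes2}.

\subsubsection*{Conventions and notation.}
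Domains of immersions are oriented and may be disconnected. The varifold $|f|$ is the pushforward of the volume measure by the oriented Gauss map, and convergence of varifolds is weak convergence of measures. An immersion is \emph{$\delta$-Cayley} if all its tangent planes lie within $\delta$ of Cayley planes. We fix an isometric embedding $M \subset \R^k$. Vectors at nearby points are compared by parallel transport. We write $A \lesssim B$ for $A \leq CB$, and $A \asymp B$ if also $B \lesssim A$. Constants may always depend on $M$ and $\mu$.

\section{Preliminaries} \label{sec:prelim}

Here we gather what we need about Cayley planes and Lawlor necks.

\subsection{Cayley planes}

The following facts are standard; see~\cite{HL, Joyce-book, McLean}. Write $\F = \Lambda^2_7$, normed so that its unit vectors $v$ are the K\"ahler forms of orthogonal complex structures $J_v$. For each of these, $\Phi = \frac12 v^2 + \operatorname{Re} \Omega_v$ for a complex volume form $\Omega_v$. There is a parallel $\F$-valued $4$-form $\tau$ with $\ip{\tau}{v} = \operatorname{Im} \Omega_v$. Its components span the summand $\Lambda^4_7$ of $\Lambda^4_+ = \Lambda^4_1 \oplus \Lambda^4_7 \oplus \Lambda^4_{27}$, and $\Lambda^4_-$ is irreducible. For a Cayley plane $P$, put
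$$ E_P = \{ v \in \F : v|_P = 0 \}. $$
\begin{itemize} \setlength\itemsep{-1mm}
\item The space $E_P$ has dimension $4$. If $v \in E_P$ is a unit vector, then $P$ is special Lagrangian for $(v, \Omega_v)$. The unit vectors $v \perp E_P$ make $P$ complex, and they induce all the orthogonal complex structures on $P$ compatible with its orientation.
\item The Cayley planes in $\R^8$ form one $\Spin$-orbit $\cC \cong \mathrm{SO}(7)/(\mathrm{SO}(3) \times \mathrm{SO}(4))$.
\item Near $\cC$, the zero set of $\tau$ in the Grassmannian is $\cC$. The derivative of $\tau$ at $P \in \cC$ has image $E_P$.
\item The linearized equation on $P$ is the Euclidean Dirac operator $DV = d(V \hk \tau)|_P$, from $P^\perp$-valued to $E_P$-valued functions. Its fundamental solution $\mathsf G$ is homogeneous of degree $-3$.
\end{itemize}

Define $K_P \colon (\R^8)^* \otimes \F \to P^\perp$ by $\ip{K_P \xi}{V} = -(\xi \wedge (V \hk \tau))(P)$, with the $\F$ factors contracted.

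\begin{lemma} \label{lemma:span}
A $4$-form vanishes on all Cayley planes if and only if it lies in $\Lambda^4_7$. If $K_P \xi = 0$ for all $P \in \cC$, then $\xi = 0$.
\end{lemma}
\begin{proof}
The self-dual and anti-self-dual parts of $P$ each have squared norm $\frac12$. The component along $\Phi$ has squared norm $\frac1{14}$, and the $\Lambda^4_7$ component is zero. So $P$ has nonzero components in exactly the other three summands, which are irreducible and inequivalent. This proves the first claim.

For the second, let $\beta = \xi \wedge \tau \in \Lambda^5$. Since $\tau(P) = 0$, the hypothesis says that $V \hk \beta$ vanishes on all Cayley planes for every $V$. Thus $V \hk \beta$ is self-dual. It is also annihilated by $V$, so its square is zero. Hence $\beta = 0$. The map $\xi \mapsto \xi \wedge \tau$ is an isomorphism by Fern\'andez~\cite{Fernandez}.
\end{proof}

We say that two Cayley planes form a \emph{negative pair} if they meet transversely with negative sign.

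\begin{lemma} \label{lemma:negative}
Negative pairs exist. If $(P,P')$ is one, then $E_P \cap E_{P'}$ is a line. For one of the two unit vectors $v$ in this line there are $J_v$-unitary coordinates in which $P = \R^4$ and $P' = \operatorname{diag}(e^{i\theta_1}, \ldots, e^{i\theta_4}) \R^4$, where $\theta_i > 0$ and $\sum \theta_i = \pi$.
\end{lemma}
\begin{proof}
The intersection is nonzero because $4 + 4 > 7$. If it had dimension two or more, some unit vector would be orthogonal to both spaces. Both planes would then be complex for the same complex structure, and would meet positively.

For a unit vector $v \in E_P \cap E_{P'}$ both planes are special Lagrangian. A transverse pair of special Lagrangian planes has the stated form with $\theta_i \in (0,\pi)$ and $\sum \theta_i = j\pi$, and its intersection sign is $(-1)^j$. So it is negative exactly when $j$ is $1$ or $3$. Replacing $v$ by $-v$ exchanges these two cases.
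\end{proof}

\subsection{Lawlor necks}

Let $(P,P')$ be a negative pair. By Lemma~\ref{lemma:negative} and Lawlor~\cite{Lawlor} (see also~\cite{Joyce-V}), there are special Lagrangian submanifolds $\cL_t = t^{1/4} \cL_1 \cong \R \times S^3$, for $t > 0$, asymptotic to $P \cup P'$. They are Cayley, and they depend smoothly and equivariantly on the pair. The ends of $\cL_1$ are graphs of normal fields $Y + O(|x|^{-4})$, with corresponding bounds on derivatives. On each plane, $Y$ is a nonzero multiple of $J_v \nabla |x|^{-2}$.

Let $\chi$ be a radial cutoff equal to $1$ near the origin, and set
\begin{equation} \label{eq:kappa}
\kappa = D(\chi Y) \quad \text{on $(P \cup P') \setminus \{0\}$}.
\end{equation}
This is supported in two annuli. The integral $\int_P \kappa$ is a nonzero multiple of $v$, independent of $\chi$. Applying Stokes's theorem to $\tau$ on the neck gives $\int_{P'} \kappa = -\int_P \kappa$. We scale $\cL_1$ so that
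$$ v(P,P') := \int_P \kappa $$
is a unit vector. Then $v(P,P') = -v(P',P)$ spans $E_P \cap E_{P'}$, and it is continuous and $\Spin$-equivariant in the pair. By equivariance, every unit vector of $E_P$ equals $v(P,P')$ for some $P'$.

\begin{lemma} \label{lemma:neck}
Let $e$ be a section of $E$ over $\cL_1$. If $e = O(|x|^{-7/2})$, then $DV = e$ has a solution $V = O(|x|^{-5/2})$. If $e = O(|x|^{-9/2})$, it has a solution $V = O(|x|^{-3})$. These bounds hold in weighted H\"older norms, uniformly on compact sets of negative pairs.
\end{lemma}
\begin{proof}
The flat Dirac operator has no homogeneous solutions with degree in $(-3,0)$. By Lockhart--McOwen~\cite{LM}, $D$ is Fredholm at rate $-\frac52$, and its cokernel consists of solutions of the adjoint equation which are $O(|x|^{-3})$. On a special Lagrangian, $D$ is identified with $d^* \oplus d^+$ on $1$-forms, up to constants and the choice of orientation. An element of the cokernel is thus a function $u$ and a self-dual form $\beta$ with $du + d^*\beta = 0$. Then $u$ is harmonic and decays, so $u = 0$ and $\beta$ is closed. Since $\cL_1 \cong \R \times S^3$, we can write $\beta = d\gamma$ with $\gamma = O(|x|^{-2})$. Stokes's theorem gives $\int |\beta|^2 = 0$. This proves the first claim.

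In the second case the same $V$, cut off to an end, solves the flat Dirac equation with a right hand side which is $O(|x|^{-9/2})$. It decays, so it is the convolution of that right hand side with $\mathsf G$, which is $O(|x|^{-3})$.
\end{proof}

\section{Almost Cayley immersions} \label{sec:almost}

The aim of this section is the following approximate version of Theorem~\ref{thm:main}. We will not need any bound on the curvature or the volume of the immersion.

\begin{thm} \label{thm:almost}
Let $\mu$ be a closed smooth positive density, and let $\delta > 0$. Every neighbourhood of $\mu$ contains $c^{-1}|f|$, for some $\delta$-Cayley immersion $f$ of a closed $4$-manifold and some positive integer $c$.
\end{thm}

It suffices to produce $C\delta$-Cayley immersions for all small $\delta$, with $C$ independent of $\delta$.

\subsection{A positive polyhedral cycle}

The Levi-Civita connection splits $T_{(x,P)} G$ as the sum of $P$, $P^\perp$, and the vertical space. Let $\Theta_0$ be the $4$-current on $G$ given by the horizontal $4$-vector $P$ times $\mu$.

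\begin{lemma} \label{lemma:lift}
There is a smooth closed $4$-current $\Theta$ on $G$ such that every term of $\Theta - \Theta_0$ has a vertical factor.
\end{lemma}
\begin{proof}
Regard $\Theta_0$ as a $16$-form. It has the full vertical degree $12$, and its fibre integral is $T_\mu$. Since $\cC$ has nonzero Euler characteristic, a multiple $\mathsf e$ of the Euler form of the vertical bundle has fibre integral $1$. The part of $\Theta_0 - \mathsf e \wedge \pi^* T_\mu$ of vertical degree $12$ has fibre integral zero. It is therefore the vertical differential of a form $b$ of vertical degree $11$. Take $\Theta = \mathsf e \wedge \pi^* T_\mu + db$. Then $\Theta - \Theta_0$ has vertical degree less than $12$, which is the claim.
\end{proof}

We regard $G$ as a submanifold of $\R^k \times \Lambda^4 \R^k$. Points near $G$ are projected to $M$ by applying the nearest point retraction to the first coordinate. Call an oriented affine $4$-simplex \emph{positive} if it lies within $C\delta$ of some $(x,P) \in G$, and its projection to $M$ is an embedding with oriented tangent planes within $C\delta$ of $P$.

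\begin{prop} \label{prop:polyhedral}
There is a cycle $Z$ which is a finite sum of positive simplices with positive rational coefficients, and whose projected varifold tends to $\mu$ as $\delta \to 0$.
\end{prop}
\begin{proof}
We choose $L$ large, and then $r$ small depending on $\delta$ and $L$. Implicit constants are independent of all three. Let $g_*$ be the metric on $G$ in which vectors of lengths $r$, $\delta r$, $\delta$ in the three summands of $TG$ become unit vectors. Distances and masses in this proof refer to $g_*$.

A ball of bounded radius about $(x,P)$ is comparable to a box with sides $r$ along $P$, $\delta r$ along $P^\perp$, and $\delta$ along the fibre. So the masses of $\Theta_0$ in unit balls are all comparable to one number $m$. Also, a maximal $1$-separated set $\{z\}$ has boundedly many points in each bounded ball. Choose a partition of unity $\phi_z$, supported in the balls $B(z,2)$, with bounded gradients. By Lemma~\ref{lemma:lift}, the mass of $\Theta - \Theta_0$ in a unit ball is $O(r\delta^{-4}) m$.

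\emph{Step 1: General position.} All simplices in Step 2 have bounded diameter, so each vertex belongs to boundedly many of them. Move the points $z$ one at a time, by distance at most $1$, keeping their projections to $P$ away from the affine spans of those of up to four earlier points. We can thus arrange that any five points at bounded distance project to a uniformly nondegenerate simplex of size $r$ in $P$. Their heights over $P$ are $O(\delta r)$. Hence they span a simplex which is positive for one of its two orientations.

\emph{Step 2: A signed cycle.} For a normal $j$-current $S$ on $G$, put
$$ \Pi S = \sum_{z_0, \ldots, z_j} S(\phi_{z_0} d\phi_{z_1} \wedge \cdots \wedge d\phi_{z_j}) \, [z_0, \ldots, z_j]. $$
This is the dual of Whitney's map, so $\partial \Pi = \Pi \partial$. Each coefficient is bounded by a multiple of the nearby mass of $S$.

Given $(x,P) \in G$ and an oriented orthonormal frame $u$ of $P$, define a cube $Q_u \colon [-L,L]^4 \to G$ by sending $t$ to the parallel translate of $P$ at $\exp_x (r\sum t_i u_i)$. Give the set of frames the measure $du$ induced by $(2Lr)^{-4} \mu$, and let $\Theta_L = \int Q_u \, du$. For fixed $t$, this parallel transport preserves the natural volume on the space of frames. The tangent $4$-vectors of $Q_u$ approach the horizontal $4$-vector, in the metric $g_*$, as $r \to 0$. Hence for small $r$ the mass of $\Theta - \Theta_L$ in any unit ball is at most $m/L$.

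Triangulate the cube in the standard way with a large but fixed mesh. Replace each vertex by a nearest point $z$, and call the resulting chain $Q_u'$. It is locally a graph over $P$, made of positive simplices. The chain maps $\Pi$ and ``replace each vertex'' both move simplices a bounded distance. Coning inductively over skeleta gives a chain homotopy between them. Thus
$$ \Pi \partial Q_u - \partial Q_u' = \partial H_u, $$
where $H_u$ has bounded coefficients, consists of simplices of bounded diameter, and lies within bounded distance of $\partial Q_u$. It follows that
$$ Z_0 = \int Q_u' \, du + Z_1, \qquad Z_1 = \int H_u \, du + \Pi(\Theta - \Theta_L), $$
is a cycle. A bounded neighbourhood of the boundary makes up a fraction $O(1/L)$ of the cube. So the coefficients of $Z_1$ are $O(m/L)$.

\emph{Step 3: Cancelling negative terms.} Let $\sigma$ be a positive simplex with a negative coefficient in $Z_1$. Consider the cubes which pass within bounded distance of $\sigma$ at a point well inside the cube. Their total weight is $\gtrsim m$. Each such $Q_u'$ is locally a piecewise linear graph over $P$, and so is $\sigma$. The difference of the two graphs has size $O(\delta r)$ and slope $O(\delta)$ in the first coordinate, and size $O(\delta)$ in the second. Extend this difference piecewise linearly, with the same bounds, so that it vanishes outside a bounded neighbourhood. This bends a bounded piece of $Q_u'$, keeping its boundary fixed, into a positive chain containing $\sigma$.

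Making this replacement for a fraction $O(1/L)$ of the weight cancels the negative coefficient. Each part of a cube is used by boundedly many $\sigma$. So for large $L$ we can treat all $\sigma$ at once, and we obtain a positive cycle. It differs from $\int Q'_u \, du$ by a fraction $O(1/L)$ of the volume. Finally we triangulate it. The cycle condition is a rational linear system, so we can perturb the coefficients to be rational.
\end{proof}

\subsection{Removing the singularities}

A map between manifolds of equal dimension is \emph{simply branched} if near each point it is either a diffeomorphism or of the form $(b,w) \mapsto (b,w^2)$ with $w \in \C$.

\begin{lemma} \label{lemma:fill}
Let $p$ be a proper simply branched map to $S^3$, or to $S^2 \times [0,1]$. Then the disjoint union of some number of copies of $p$ extends to a proper simply branched map to $B^4$, or to $B^3 \times [0,1]$, respectively.
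\end{lemma}
\begin{proof}
We may first change $p$ by a cobordism over a collar. Moving each branch curve on its own sheets, we can assume that the branch curves embed disjointly in the base. Such coverings of degree $d \geq 2$ are classified up to cobordism by maps to Brand's space~\cite{Brand}
$$ \mathcal B_d = B\mathfrak S_d \cup (E\mathsf H \times_{\mathsf H} D^2), \qquad \mathsf H = \mathrm O(2) \times \mathfrak S_{d-2}. $$
Here $\mathsf H$ acts on the $w^2$-disc $D^2$ through its action on $w$. The boundary of the disc bundle is attached by the classifying map of the unbranched covering over it. A homotopy transverse to the zero section pulls back to a cobordism.

Transpositions generate $\mathfrak S_d$, so $\mathcal B_d$ is simply connected. By the Thom isomorphism, its reduced rational homology in degree $j$ is $H_{j-2}(B\mathrm O(2); \Q^{\mathrm{tw}})$, with coefficients twisted by the determinant. This vanishes for $j \leq 3$. Hence $\pi_2 (\mathcal B_d)$ and $\pi_3 (\mathcal B_d)$ are finite.

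Let $l$ be the order of the class of $p$. Take $l$ copies of $p$, and deform them separately so that they are branched over disjoint balls of the sphere. The class of their union in $\pi_*(\mathcal B_{ld})$ is $l$ times the image of the class of $p$ under addition of trivial sheets. So it is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:almost}]
Take $Z$ from Proposition~\ref{prop:polyhedral}, and let $c$ clear its denominators. Take as many copies of each simplex as its coefficient in $cZ$. Glue their $3$-faces in pairs with opposite boundary orientations. We obtain a pseudomanifold $X$ with a map to $M$. All simplices containing a given face have tangent planes within $C\delta$ of one Cayley plane $P$.

\emph{Step 1: Flattening.} We treat the faces $\alpha$ of dimensions $0,1,2,3$ in this order. We arrange that a neighbourhood of $\alpha$ in $X$ maps into a smooth $C\delta$-Cayley $4$-manifold $S_\alpha$. Suppose this has been done near $\partial \alpha$. Choose a germ $S_\alpha$ of a graph over $P$, of slope $O(\delta)$, which contains the image of $\alpha$ and agrees with the earlier choices near $\partial\alpha$. The adjacent simplices have height $O(\delta) \operatorname{dist}(\cdot, \alpha)$ over $S_\alpha$, and this height vanishes near $\partial\alpha$. Multiply it by a cutoff function of $\operatorname{dist}(\cdot,\alpha)/\eps$ which vanishes near $\alpha$, with $\eps$ small. Slopes grow by at most a fixed factor.

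All simplices are positively oriented. So the map is now an immersion off the $2$-skeleton, and near each face $\alpha$ it is a branched covering of $S_\alpha$.

\emph{Step 2: Making the branching simple.} Choose small balls about the vertices and much thinner tubes about the edges, in the manifolds $S_\alpha$. Along each $2$-face the covering is $w \mapsto w^d$ in the normal directions. In a still thinner neighbourhood, replace it by a covering with $d-1$ parallel simple branch surfaces, extending into the tubes and balls.

The covering over the boundary $S^2 \times [0,1]$ of each tube is now simply branched. Replace $X$ by a number of copies, and refill the tubes using Lemma~\ref{lemma:fill}. Then do the same for the balls, choosing their boundary spheres transverse to the branch set. The degrees are unchanged, so the normalized varifold is unchanged. We obtain a closed manifold $\Sigma$ and a map to $M$ which is locally a simply branched map to a $C\delta$-Cayley submanifold $S$.

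\emph{Step 3: Removing the branching.} Let $B \subset \Sigma$ be the branch surface. Locally orient $B$. In normal coordinates on $S$, the map is $(b,w) \mapsto \exp_b^S (w^2)$, where $w$ lies in a square root $\mathcal W$ of the normal bundle of $B$ in $S$. Along $B$ there is an orthogonal complex structure $J$ on $TM$, within $C\delta$ of some $J_v$, for which $TB$ and $TS$ are complex with their given orientations. Reversing the orientation of $B$ reverses both $J$ and the complex structure of $\mathcal W$. So $\operatorname{Hom}_\C(\mathcal W, TS^\perp)$ is a globally defined real bundle of rank $4$ over the surface $B$. It has a nowhere vanishing section $\lambda$.

Displace the map normally to $S$ by $\eps \lambda(w)$, cut off at $|w| = w_0$. Inside the cutoff the new tangent plane is within $O(w_0)$ of the $J$-complex plane
$$ TB \oplus \{ (2w\dot w, \eps\lambda \dot w) : \dot w \in \mathcal W \}. $$
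In the cutoff region it is within $O(\eps/w_0)$ of $TS$. Taking $w_0$ and then $\eps$ small, we get a $C\delta$-Cayley immersion. Steps 1 and 3 change the normalized varifold by an arbitrarily small amount.
\end{proof}

\subsection{Averaging}

A Cayley immersion satisfies $\int f^*\ip{\tau}{s} = 0$ for every section $s$ of $\F$. We now arrange that this holds \emph{exactly}, on average over a family. Write $\mu = \int \mu_x \, dx$.

\begin{prop} \label{prop:family}
For every $\delta > 0$ there are a closed manifold $\Sigma$, a constant $c > 0$, a smooth compact family of $\delta$-Cayley immersions $f_y \colon \Sigma \to M$, and a smooth probability measure $dy$, such that:
\begin{enumerate}[(a)] \setlength\itemsep{-1mm}
\item the map $y \mapsto f_y(p)$ is a submersion for each $p$;
\item $c^{-1} \int |f_y| \, dy = \int \nu_x \, dx$, where $\nu_x$ is continuous in $x$ and within $\delta$ of $\mu_x$ in the bounded Lipschitz distance;
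\item the current $c^{-1} \int (f_y)_*[\Sigma] \, dy$ is a smooth closed form $T$, with $|T - T_\mu| \leq \delta$ and $\pi_7 T = 0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\psi_y$ be the time one flow of the gradient of $x \mapsto y \cdot x$ on $M$, for $y \in \R^k$. Let $dy$ be supported very near $0$. Averaging over $\psi_y$ is a smoothing operator. It turns weak convergence of varifolds into smooth convergence of the currents, and into uniform convergence of the measures $\nu_x$.

Write $\mu = \mu_1 + \eps\mu_0$ with $\mu_1$ positive. Apply Theorem~\ref{thm:almost} to each summand, taking copies so that $c$ is the same for both. Compose with $\psi_y$. This gives (a) and (b), and the averaged current is $T_1 + \eps T_0$, where $T_1$ and $T_0$ are as close as we like in $C^3$ to $T_{\mu_1}$ and $\Phi$. Note that $\pi_7 T_{\mu_1} = 0$.

Now consider the equation
$$ \pi_7 \big(T_1 + \eps (\exp d^*s)^* T_0\big) = 0 $$
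for a section $s$ of $\F$. At $s = 0$ and $T_0 = \Phi$ its linearization is a nonzero multiple of $\pi_7 dd^* s$, which is a multiple of $\nabla^*\nabla s$. This is invertible by~\eqref{eq:hyp}. The implicit function theorem gives a solution which is small in $C^{2,1/2}$, and it is smooth by ellipticity. We compose the immersions of the second summand with the inverse of $\exp d^* s$.
\end{proof}

\section{Networks of necks} \label{sec:networks}

In this section we decide where the necks will go. We begin in $\R^8$.

\subsection{Flat networks}

\begin{defn}
A \textbf{network} is a finite indexed family of affine Cayley planes $P_i$, together with a set of negative pairs $\{P_i,P_j\}$ called \emph{joints}. We require that on each plane, the intersection points belonging to its joints are distinct. Weights $t_{ij} = t_{ji}$ on the joints produce the \emph{charges}
$$ q_i = \sum_j t_{ij} \, v(P_i,P_j) \in E_{P_i}, $$
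which satisfy $\sum q_i = 0$. The network is \textbf{controllable} if every system $q_i \in E_{P_i}$ with $\sum q_i = 0$ is produced by strictly positive weights.
\end{defn}

\begin{prop} \label{prop:network}
Let $P_1, \ldots, P_4$ be affine Cayley planes, not necessarily distinct, and let $y_i \in P_i$. Then they belong to a controllable network in which all the joints on $P_i$ lie within distance $1$ of $y_i$.
\end{prop}
\begin{proof}
We first work with linear planes. For $S \subseteq \cC$, call a system $\sigma(P) \in E_P$, $P \in S$, \emph{monotone} if
\begin{equation} \label{eq:monotone}
\ip{\sigma(P) - \sigma(P')}{v(P,P')} \geq 0
\end{equation}
for all negative pairs in $S$. Call it \emph{constant} if the $\sigma(P)$ are the orthogonal projections of one vector of $\F$.

\emph{A monotone system on all of $\cC$ is constant.} Let $(P,P')$ be a negative pair and let $v = v(P,P')$. Both planes are special Lagrangian for $v$. So $P' = gP$ for some $g$ in the stabilizer $\mathrm{SU}(4)$ of $v$, and $v(g^jP, g^{j+1}P) = v$ for all $j$. Choose $l \geq 2$ with $g^l$ close to the identity. By continuity, $(g^{l-1}P, P)$ is a negative pair with the same $v$. Summing~\eqref{eq:monotone} around this cycle gives zero. Hence equality always holds in~\eqref{eq:monotone}.

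Fix a unit vector $v$. All special Lagrangian planes for $v$ near a given one have a common partner $P'$ with $v(P,P') = v$. So $\ip{\sigma(P)}{v}$ is locally constant on the connected space $\mathrm{SU}(4)/\mathrm{SO}(4)$ of planes with $v \in E_P$. It therefore defines a function of $v$ alone, whose homogeneous extension is linear on each $E_P$. Any two vectors lie in some $E_P$, so this function is linear. This proves the claim.

\emph{The same holds for some finite $S$.} By compactness there is a finite set $S_0$ such that, for every $P \in \cC$, the vectors $v(P,P')$ with $P' \in S_0$ positively span $E_P$. A monotone system on $S \supseteq S_0$ then satisfies $|\sigma(P)| \leq C_P \max_{S_0} |\sigma|$. Suppose every finite $S \supseteq S_0$ had a nonconstant monotone system. We could normalize its restriction to $S_0$ to be a unit vector orthogonal to the constant systems. Tychonoff's theorem would then give such a system on all of $\cC$, a contradiction.

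Fix such an $S$, with all its negative pairs as joints. The monotone systems form the dual of the cone of charges produced by nonnegative weights. By Farkas's lemma, that cone is the whole subspace $\sum q_i = 0$. Since it is a subspace, the weights can be taken strictly positive.

\emph{Adding planes.} Controllability is preserved when we add a plane $P$ together with joints whose vectors positively span $E_P$. Indeed, we first produce the charge on $P$, and then correct the others. For each $P_i$, choose auxiliary planes meeting it negatively near $y_i$, whose vectors positively span $E_{P_i}$. Attach the auxiliary planes to $S_0$, and then attach each $P_i$ to its auxiliary planes. Small generic translations of all planes other than $P_1, \ldots, P_4$ make the intersection points distinct.
\end{proof}

The spaces $E_{P_i}$ of a network with a joint span $\F$, by Lemma~\ref{lemma:negative}. So controllability is an open condition. It follows that when the $y_i$ lie in a fixed ball, finitely many networks and their small perturbations serve for all the data. We thus have uniform bounds on the number of planes, on the location, separation and transversality of the joints, and on the weights needed to produce given charges. In particular, zero charge is produced by weights in a fixed interval $[1,C]$.

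\subsection{Installing the networks} \label{sec:install}

Take the family of Proposition~\ref{prop:family}. From now on we multiply the metric of $M$ by $h^{-2}$, where $h$ is small. The curvature becomes $O(h^2)$. By~\eqref{eq:hyp} and Rellich's theorem, sections of $\F$ satisfy
\begin{equation} \label{eq:poincare}
\int_M |s| \lesssim h^{-1} \int_M |\nabla s|.
\end{equation}
We also use the norm
$$ |s|_* = \int_M \sup_{B(x,1)} \big( |\nabla s| + |\nabla^2 s| \big) \, dx. $$
Let $y_1, y_2, \ldots$ be equidistributed for $dy$. Let $\Sigma'$ be the disjoint union of the immersions $f_{y_1}, \ldots, f_{y_N}$, and put $n = Nch^4$.

\textbf{Order of choices.} We write $o(1)$ for a quantity which, with all other constants fixed, is made arbitrarily small by taking first $\delta$ small, then $h$ small, and then $N$ large. Constants never depend on $\delta$, $h$, or $N$.

Let $H$ be a large constant. Choose a maximal $H$-separated set in $\Sigma$, for the metric induced by one member of the family. Call its copies in $\Sigma'$ the \emph{ports}. We have:
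\begin{enumerate}[(S1)] \setlength\itemsep{-1mm}
\item Each intrinsic ball of fixed radius in $\Sigma'$ is $o(1)$-close in $C^3$ to an affine Cayley plane, in normal coordinates. We call such a ball a \emph{sheet}.
\item If $\phi$ is a Lipschitz function on the Grassmann bundle, supported over a unit ball, then
$$ \Big| \int_{\Sigma'} \phi - n \iint \phi \, d\mu_x \, dx \Big| \leq o(1) \, n \, \|\phi\|_{C^{0,1}}. $$
\item The number of ports in each unit ball of $M$ is $\asymp nH^{-4}$, with constants independent of $H$.
\end{enumerate}
The first holds because the family is compact and $h$ is chosen after it. The second is Proposition~\ref{prop:family}(b). For the third, Proposition~\ref{prop:family}(a) shows that the distribution of $f_y(p)$ has a density which is uniformly continuous, in $p$ and in the point of $M$, for the original metric. The sum of these densities over the ports of $\Sigma$ is thus comparable to $H^{-4}$ times their integral over $\Sigma$.

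Choose a maximal $1$-separated set of points $z \in M$. On the set of ports in each ball $B(z,3)$, put an expander graph, that is, a graph with bounded degree and Cheeger constant bounded below~\cite{HLW}. Let $\Gamma$ be the union of these graphs. Its degree is bounded independently of $H$. We now make two kinds of choices.
\begin{itemize}
\item For each port $p$ we choose a \emph{companion} sheet passing near $p$. We take its plane $P'$ to form a negative pair with the plane $P$ at $p$, in a fixed compact set of such pairs. Since $E_P + E_{P'} = \F$, there is a bounded linear splitting $S_p \colon \F \to E_P \oplus E_{P'}$ of the sum map, with $S_p(q) = (q,0)$ for $q \in E_P$.
\item For each edge $pp'$ of $\Gamma$ we apply Proposition~\ref{prop:network} to the sheets at $p$ and $p'$ and their companions. We use points $y_i$ which are far apart for different edges at the same port. We then choose sheets of $\Sigma'$ close to the other planes of that network.
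\end{itemize}
All the joints of a network lie within a fixed distance of its edge. We require each newly chosen sheet to be disjoint, as a subset of $\Sigma'$, from all earlier ones and from the sheets at the ports. This is possible for the following reason. The points of $\Sigma'$ with position and tangent plane within the fixed tolerance of given ones have volume $\gtrsim n$, by (S2). The excluded points nearby have volume $\lesssim nH^{-4}$, by (S3). We fix $H$ large enough, and from now on constants may depend on it.

The joints now correspond to double points of $\Sigma'$, whose preimages are uniformly separated in $\Sigma'$. All other double points will be ignored. The next lemma is the reason for using expanders.

\begin{lemma} \label{lemma:flow}
Let $q_p \in \F$ be vectors at the ports, with $|q_p| \leq 1$ and $|\sum_p \ip{q_p}{s(p)}| \leq n|s|_*$ for all sections $s$. Then there are vectors $F_{pp'} = -F_{p'p} \in \F$ on the edges of $\Gamma$ with $|F_{pp'}| \lesssim 1$ and $\sum_{p'} F_{pp'} = q_p$.
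\end{lemma}
\begin{proof}
Given arbitrary vectors $s_p$ at the ports, let $\mathcal E = \sum_{pp'} |s_p - s_{p'}|$. By duality it suffices to prove $|\sum \ip{q_p}{s_p}| \lesssim \mathcal E$.

Let $s_z$ be the mean of the $s_p$ in $B(z,3)$. The Cheeger bound is an $\ell^1$ Poincar\'e inequality, so
$$ \sum_z \sum_{p \in B(z,3)} |s_p - s_z| \lesssim \mathcal E + h^2 \sum_p |s_p|. $$
The last term accounts for holonomy. If $z$ and $z'$ are within distance $4$, their balls share $\gtrsim n$ ports. So the sum of $n|s_z - s_{z'}|$ over such pairs has the same bound. Patch the $s_z$ into a section $s$ by a partition of unity supported in the balls $B(z,2)$. Then
$$ \mathcal A := n|s|_* + \sum_p |s_p - s(p)| \lesssim \mathcal E + h^2 \sum_p |s_p|. $$
By~\eqref{eq:poincare} we have $\sum |s_p| \lesssim h^{-1}\mathcal A$, so $\mathcal A \lesssim \mathcal E$ for small $h$. The hypotheses give $|\sum \ip{q_p}{s_p}| \leq \mathcal A$.
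\end{proof}

\section{Solving the Cayley equation} \label{sec:gluing}

We now insert the necks and correct the resulting immersion.

\subsection{The glued immersion and the norms}

Fix $r_0 > 0$ much smaller than the separation of the joints. Take the cutoff $\chi$ in~\eqref{eq:kappa} to pass from $1$ to $0$ between the radii $r_0/2$ and $r_0$. In each network choose weights $t_j \in [1,C]$ which produce zero charge, where $j$ now indexes the joints. Let $a > 0$ be small. At the joint $j$, replace the two sheets inside radius $r_0/2$ by the neck $\cL_{a^4 t_j}$, in normal coordinates, and interpolate using $\chi$. Call the resulting closed immersed manifold $\Sigma_a$.

For a normal field $V$ on $\Sigma_a$, let $\cT(V)$ be $(\exp V)^*\tau$, transported back to $\Sigma_a$ and divided by the volume form. This is a section of $\F$. We want to solve $\cT(V) = 0$. The linearization at $V = 0$ is $DV = d^\nabla(V \hk \tau)$. We write $E$ for the bundle given by the nearest Cayley plane, and $e^\perp$ for the part of a section $e$ orthogonal to $E$.

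Let $\rho \gtrsim a$ be a smooth function which is comparable to the distance from the joint on each neck, and equals $1$ away from the necks. Put
$$ w = \rho^{-4} \big( \rho^{1/2} + (a/\rho)^{1/2} \big). $$
Let $|\cdot|_{l}$ denote the scale invariant $C^{l,1/2}$ norm on a ball of radius comparable to $\rho$. For normal fields $V$ and sections $e$ of $\F$, define
$$ \|V\| = \sup \rho^3 |V|_{1}, \qquad \|e\| = \sup w^{-1} |e|_{0}, \qquad [e] = \sup_{s} \frac{\big|\int_{\Sigma_a} \ip{e}{s}\big|}{n|s|_*}, \qquad \tn{e} = \|e\| + [e]. $$
Here $s$ ranges over nonzero sections on $M$. The seminorm $[e]$ measures the flux needed to balance the charge $e$, after summing over all sheets.

The integral of $w$ over a neck is bounded independently of $a$. So its integral over the part of $\Sigma_a$ in a unit ball is $\lesssim n$. Integration by parts gives
\begin{equation} \label{eq:parts}
\int_{\Sigma_a} \ip{DV}{s} = -\int_{\Sigma_a} \nabla s \wedge (V \hk \tau), \qquad \text{and hence} \qquad [DV] \lesssim \|V\|.
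\end{equation}

\begin{lemma} \label{lemma:initial}
Let $\kappa_j$ be the section~\eqref{eq:kappa} at the joint $j$. Then
$$ \Big\| \cT(0) - a^4 \sum t_j \kappa_j \Big\| \lesssim a^5 + o(1), \qquad [\cT(0)] \lesssim a^4 + o(1). $$
\end{lemma}
\begin{proof}
The sheets and necks are Cayley up to $o(1)$. On the annuli, $\Sigma_a$ is the graph of $a^4 t_j \chi Y + O(a^5) + o(1)$. This gives the first estimate.

By Proposition~\ref{prop:family}(c), $N^{-1} \int_{\Sigma'} \ip{\tau}{s} \to 0$ as $N \to \infty$. For fixed $h$ the set $|s|_* \leq 1$ is precompact in $C^0$, so the convergence is uniform on it. Finally, $\Sigma_a - \Sigma'$ bounds a chain with mass $O(a^4) + o(1)$ at each joint, and $d\ip{\tau}{s} = \nabla s \wedge \tau$.
\end{proof}

\subsection{The linear problem}

Call a section \emph{neutral} if it is a sum of pieces $e_i$ of the following kind. Each $e_i$ is supported in a sheet of bounded radius, in the region at distance at least $r_0/8$ from the joints. It has bounded $C^{0,1/2}$ norm, takes values in $E_P$ for a Cayley plane $P$ approximating that sheet, and has integral zero over $P$. The sheets have bounded overlap in $\Sigma'$. For example, $\sum t_j \kappa_j$ is neutral up to $o(1)$, by our choice of weights.

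Neutral errors can be corrected without changing the necks.

\begin{lemma} \label{lemma:neutral}
For every $\theta > 0$ there is a constant $C_\theta$ such that the following holds when $a$, and then the $o(1)$ terms, are small enough. Suppose that $[e] \lesssim 1$ and that $e - e'$ is neutral. Then there is a normal field $V$, supported in $\rho \geq C_\theta^{-1}$, with
$$ \|V\|_{C^{1,1/2}} \leq C_\theta, \qquad \tn{e - DV} \leq \theta + C_\theta \|e'\|. $$
\end{lemma}
\begin{proof}
Let $L$ be large. Implicit constants in this proof are independent of $L$. Let $\zeta$ be a cutoff which vanishes for $\rho \leq 1/L$ and equals $1$ for $\rho \geq 2/L$. On the support of $\zeta$ we identify $\Sigma_a$ with $\Sigma'$, and we identify sheets of radius $2L$ with planes. For fixed $L$ the resulting errors are $O(a) + o(1)$, and we omit them.

\emph{Step 1: Reducing the pointwise error.} Each piece $e_i$ has integral zero, so $\mathsf G * e_i = O((1 + |x|)^{-4})$. Cut this field off at radius $L$, which makes an error $O(L^{-5})$. Let $U$ be the sum of these fields over $i$. Then $\|U\|_{C^{1,1/2}} \lesssim \log L$. At any point $O(L^4)$ errors overlap, so their sum is $O(1/L)$.

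Multiplying $U$ by $\zeta$ makes a further error $O(L \log L)$, in a region where $w \gtrsim L^{7/2}$. Using~\eqref{eq:parts}, we find that $\tilde e = e - D(\zeta U)$ satisfies
$$ \|\tilde e\| \lesssim L^{-1} + \|e'\|, \qquad [\tilde e] \lesssim \log L. $$

\emph{Step 2: Finding a smooth flux.} Let $\mathcal S$ be mollification on $M$ at the scale $\ell = L^{1/2}$. It commutes with $\nabla$ up to terms $O(h^2)$, which are negligible by~\eqref{eq:poincare}. Hence $|\mathcal S s|_* \lesssim \int |\nabla s|$. By the Hahn--Banach theorem there is a tensor field $\Xi_0$, with $|\Xi_0| \lesssim \log L$, such that $\int \ip{\tilde e}{\mathcal S s} = n \int_M \ip{\Xi_0}{\nabla s}$ for all $s$. Apply this with $\mathcal S s$ in place of $s$, and put $\Xi = \mathcal S^* \Xi_0$. Since $\int_{\Sigma_a} w \, |s - \mathcal S^2 s| \lesssim \ell n |s|_*$, we obtain
\begin{equation} \label{eq:flux}
\Big| \int_{\Sigma_a} \ip{\tilde e}{s} - n \int_M \ip{\Xi}{\nabla s} \Big| \lesssim \big( \ell \|\tilde e\| + o(1) \big) \, n|s|_*, \qquad |\nabla^i \Xi| \lesssim \ell^{-i} \log L \quad (i \leq 2).
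\end{equation}

\emph{Step 3: Cancelling the flux.} By Lemma~\ref{lemma:span}, the endomorphism $A_x = \int K_P^* K_P \, d\mu_x(P)$ is invertible. Define $U' = \zeta K_P A^{-1} \Xi$, where $P$ is the Cayley plane nearest to the tangent plane, and project it to the normal bundle. This field varies slowly outside the cutoff region, so
$$ \|DU'\| \lesssim (\ell^{-1} + L^{-5/2}) \log L. $$
By~\eqref{eq:parts} and (S2),
$$ \int_{\Sigma_a} \ip{DU'}{s} = \int_{\Sigma'} \zeta \ip{K_P A^{-1} \Xi}{K_P \nabla s} = n \int_M \ip{\Xi}{\nabla s} + O(L^{-4} \log L) \, n|s|_*. $$
Comparing with~\eqref{eq:flux}, we see that $V = \zeta U + U'$ satisfies
$$ \tn{e - DV} \lesssim L^{-1/2} \log L + L^{1/2} \|e'\|. $$
It remains to take $L$ large.
\end{proof}

\begin{prop} \label{prop:linear}
There is a constant $C_1$ such that the following holds when $a$, and then the $o(1)$ terms, are small enough. For every section $e$ of $\F$ over $\Sigma_a$ there is a normal field $V$ with
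$$ \|V\| \leq C_1 \tn{e}, \qquad \tn{e - DV} \leq \tfrac18 \tn{e} + C_1 \|e^\perp\|. $$
\end{prop}
\begin{proof}
Normalize $\tn{e} = 1$. In this proof, ``small'' means $O(\|e^\perp\| + a) + o(1)$ in the norm $\|\cdot\|$.

\emph{Step 1: Clearing the necks.} At each joint, cut off the $E$-component of $e$ between the radii $r_0/8$ and $r_0/4$. Split the result at $\rho = a^{1/2}$ into two parts, bounded by multiples of $a^{1/2}\rho^{-9/2}$ and $\rho^{-7/2}$. After rescaling, Lemma~\ref{lemma:neck} solves the linear equation on the neck for each part, with a solution which is $O(\rho^{-3})$. Cut off these solutions between the radii $r_0/4$ and $r_0/2$, and call their sum $V_1$.

Then $\|V_1\| \lesssim 1$, so $e_1 = e - DV_1$ has $[e_1] \lesssim 1$. Up to a small error, $e_1$ is bounded, takes values in $E$, and vanishes within $r_0/8$ of the joints.

\emph{Step 2: Moving the charges.} Let $\phi_p$ be a partition of unity on $\Sigma'$, supported in balls of radius $O(H)$ about the ports. Transfer it to $\Sigma_a$ by assigning half of each neck to each of its two sheets. Put $q_p = \int \phi_p e_1 \in \F$. Then $|q_p| \lesssim 1$, and
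$$ \Big| \sum_p \ip{q_p}{s(p)} \Big| \lesssim ([e_1] + \|e_1\|) \, n|s|_* \lesssim n|s|_*. $$
Lemma~\ref{lemma:flow} gives bounded vectors $F_{pp'}$. In the network of the edge $pp'$, prescribe the charges $S_p(F_{pp'})$ on the sheet at $p$ and its companion, $S_{p'}(F_{p'p})$ on the sheet at $p'$ and its companion, and zero on the other sheets. These sum to zero, so they are produced by bounded weights $t'_j$.

Summing over all edges, the sheet at $p$ and its companion receive $S_p(q_p)$. This is $(q_p, 0)$ up to a small error, because $q_p$ lies in $E_P$ up to a small error. Hence $e_1 - \sum t'_j \kappa_j$ is a sum of local pieces whose integrals are small. After subtracting small multiples of bump functions, it is neutral.

\emph{Step 3: Resizing the necks.} Let $Y_j$ be the normal velocity of the family $\cL_t$ at $t = a^4 t_j$. It solves the linearized equation on the neck and is $O(\rho^{-3})$. On the annuli it equals $Y + O(a)$. So $V_2 = \sum t'_j \chi Y_j$ has $\|V_2\| \lesssim 1$, and $DV_2 = \sum t'_j \kappa_j$ up to a small error.

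Thus $e - D(V_1 + V_2)$ is neutral up to a small error, and its seminorm $[\,\cdot\,]$ is bounded by~\eqref{eq:parts}. We conclude by applying Lemma~\ref{lemma:neutral} with $\theta = \frac1{16}$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $\theta$ be small, depending on $C_1$, and let $a$ be small, depending on $\theta$. By Lemma~\ref{lemma:initial} we can apply Lemma~\ref{lemma:neutral} to $-a^{-4}\cT(0)$. We obtain a field $V_0$, supported in $\rho \geq C_\theta^{-1}$, with
$$ \|V_0\|_{C^{1,1/2}} \leq C_\theta a^4, \qquad \tn{\cT(0) + DV_0} \leq 2\theta a^4. $$

We next estimate the nonlinear terms. Suppose that $V = V_0 + U$ and $\|U\|, \|W\| \leq 8C_1\theta a^4$. Enlarging $C_\theta$, the slopes $\rho^{-1}|V|_1$ and $\rho^{-1}|W|_1$ are at most a multiple of
$$ \sigma = C_\theta a^4 + C_1 \theta a^4 \rho^{-4}. $$
In particular they are $\lesssim C_1\theta$, so $\exp V$ is an immersion with tangent planes near $G$. The derivative of $\tau$ at a Cayley plane has image $E$, and $\tau$ vanishes on $\cC$. So near that plane, the part of $\tau$ orthogonal to $E$ is a smooth matrix times its part in $E$, and this matrix vanishes at the plane. It follows that
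\begin{equation} \label{eq:perp}
\|\cT(V)^\perp\| \lesssim C_1 \theta \, \|\cT(V)\|.
\end{equation}
We claim also that $\mathcal Q = \cT(V + W) - \cT(V) - DW$ satisfies
\begin{equation} \label{eq:quadratic}
\tn{\mathcal Q} \lesssim C_1 \theta \, \|W\|.
\end{equation}
Pointwise, $|\mathcal Q|_0 \lesssim \sigma \rho^{-4} \|W\|$. We have $a^4\rho^{-8} \lesssim w$ and $\rho^{-4} \leq a^{-1/4} w$. This bounds $\|\mathcal Q\|$ as claimed, once $a$ is small.

To bound $[\mathcal Q]$, apply the homotopy formula to $t \mapsto \exp(tV)$. Since $\tau$ is parallel,
$$ \cT(V) - \cT(0) = d^\nabla \eta(V) + R(V), \qquad \eta(V) = \int_0^1 \partial_t \hk (\exp tV)^*\tau \, dt. $$
Here $R$ comes from the curvature of $\F$, and $|R(V+W) - R(V)| \lesssim h^2 |W|_1$. Its contribution to $[\mathcal Q]$ is $o(1)\|W\|$, by~\eqref{eq:poincare}. Moreover,
$$ |\eta(V+W) - \eta(V) - W \hk \tau| \lesssim \sigma \rho^{-3} \|W\|. $$
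Integrating by parts as in~\eqref{eq:parts} proves~\eqref{eq:quadratic}. The same argument gives $\tn{\cT(V_0) - \cT(0) - DV_0} \leq C_\theta' a^8 + o(1)$. Hence $\tn{\cT(V_0)} < 3\theta a^4$.

Now iterate. Given $V_i$, apply Proposition~\ref{prop:linear} to $e = -\cT(V_i)$, obtaining $W_i$, and set $V_{i+1} = V_i + W_i$. By~\eqref{eq:perp} and~\eqref{eq:quadratic},
$$ \tn{\cT(V_{i+1})} \leq \big( \tfrac18 + C C_1^2 \theta \big) \tn{\cT(V_i)} \leq \tfrac14 \tn{\cT(V_i)}, $$
if $\theta$ was chosen small enough. Thus $\sum \|W_i\| \leq 4C_1\theta a^4$, and the iteration stays in the allowed range. It converges in $C^{1,1/2}$ to a field $V$ with $\cT(V) = 0$.

The immersion $\exp V$ is therefore Cayley. Its sheets are minimal, so they are smooth by elliptic regularity. Its varifold, divided by $Nc$ and measured in the original metric, tends to $\mu$ as $a$ and the $o(1)$ terms tend to zero. Indeed, the region $\rho \leq a^{1/2}$ holds a vanishing fraction of the volume, and outside it the slope over $\Sigma'$ tends to zero.
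\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $\mu = \mu_0$. For $u$ in the closed unit ball of $\R^k$, let $X_u$ be the gradient of $x \mapsto u \cdot x$ for the original metric, and let $\psi_{hu}$ be its flow for time $h$. In the rescaled metric, $\psi_{hu}$ is locally a translation by the tangential part of $u$, up to $O(h)$. So the pointwise estimates, and properties (S1)--(S3), hold equally for $\psi_{hu}(\Sigma_a)$.

We must check the second estimate of Lemma~\ref{lemma:initial}. Since $X_u$ is a gradient, $\pi_7 \, d(X_u \hk \Phi) = 0$. Using $\pi_7 T = 0$ and $|T - \Phi| \leq \delta$, we find in the original metric that
$$ \Big| \int_M \ip{\tau}{s} \wedge (\psi_{hu})_* T \Big| \leq h \Big| \int_M d\ip{\tau}{s} \wedge \big(X_u \hk (T - \Phi)\big) \Big| + C_T h^2 \int_M |s| \leq o(1) \, h \int_M |\nabla s|. $$
Here $C_T$ depends on $T$, which is chosen before $h$. After rescaling, this contributes $o(1)$ to $[\cT(0)]$, as required.

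We can therefore run the iteration for all $u$. At the $i$th step we need only choose $W_i$ so that $\|W_i\|$ and $\tn{\cT(V_i) + DW_i}$ lie below given geometrically decreasing bounds. We can relax these bounds slightly to make them strict. The conditions are then convex in $W_i$ and open in $u$, so a partition of unity makes $W_i$ continuous in $u$. The same applies to $V_0$. We obtain a continuous family $f_u$ of Cayley immersions, each within $O(a)$ of $\psi_{hu}(\Sigma_a)$.

Let $x \in M$. As in Section~\ref{sec:install}, there is a sheet of radius $2$ with no joints, centred within $\frac1{100}$ of $x$. Let $P \subset T_xM$ approximate it. Let $p$ range over the unit ball of this sheet, and let $u$ range over the unit ball of $P^\perp$. In normal coordinates at $x$, the map $(p,u) \mapsto f_u(p)$ is within $\frac1{10}$ of the identity of $B^4 \times B^4$. By degree theory its image contains $x$.
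\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The $\Lambda^4_7$ component of a harmonic form is parallel~\cite{Joyce-book}, so it vanishes by~\eqref{eq:hyp}. By Lemma~\ref{lemma:span}, every harmonic $4$-form is then given by a smooth signed density on $G$. Adding small multiples of these to $\mu$ shows that $\cK$ is open.

By Theorem~\ref{thm:main}, the closure of the convex cone generated by the classes of Cayley immersions contains $\cK$. Since $\cK$ is open, that convex cone itself contains $\cK$. A rational point of the cone is a positive combination of linearly independent generators, so the coefficients are rational. Clear denominators and take a disjoint union.
\end{proof}

\section{Discussion} \label{sec:discussion}

We end with some consequences, the limits of the result, and a few questions.

\subsection{Smith immersions and minimizing cycles}

A Cayley immersion is a Smith immersion for its induced metric~\cite[Section 5.2]{IK}. Corollary~\ref{cor:main} therefore shows that the topological lower bound for the $4$-energy in~\cite[Section 3.1]{IK} is attained in a multiple of every rational class in $\cK$, for a suitable domain. Similarly, every mass minimizing cycle in such a multiple is Cayley. In particular, the stable norm on $H_4(M;\R)$ agrees on the open cone $\cK$ with the linear function given by $[\Phi]$.

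If $s$ is a parallel section of $\Lambda^2_7$, then $\ip{\tau}{s}$ is a closed form which vanishes on Cayley submanifolds. For a generic flat $\Spin$-structure on $T^8$, no nonzero integral class pairs to zero with all these forms. Such a torus has no closed Cayley submanifolds, so~\eqref{eq:hyp} cannot simply be dropped.

\subsection{Questions for future study}

\textbf{Embeddings and fibrations.} Our submanifolds have many double points, and the members of the covering family meet each other. So Theorem~\ref{thm:main} gives neither a Cayley fibration nor a Smith submersion. It does show that McLean's obstructions never prevent $M$ from being covered by a family of Cayley submanifolds. Does every compact manifold with holonomy $\Spin$ contain an \emph{embedded} one?

\textbf{Effective bounds.} We have no control on the multiple in Corollary~\ref{cor:main}. Is the least volume of a closed Cayley submanifold bounded in terms of the volume and topology of $M$?

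\textbf{The $\mathrm G_2$ calibrations.} We used that Cayley sheets meet in isolated points, and that a neck can be inserted at any negative intersection. Associative sheets are generically disjoint, while coassociative sheets meet along curves. Is there an analogue of Theorem~\ref{thm:main} for either calibration?

\end{document}
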